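\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\providecommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\tin}{t_{\rm in}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\title[Blow-Up under Strong Stratification]{Blow-Up under Strong Stratification for the Inviscid 3D Boussinesq System}
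\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that stable stratification, however strong, does not prevent singularities in the inviscid Boussinesq system on $\R^3$. When the buoyancy frequency $\sigma$ is large, every nontrivial smooth, compactly supported circular vortex has a smooth, compactly supported perturbation of size $\sigma^{-M}$ in $H^s$ that blows up at a time of order $\log\sigma$. Here $M$ and $s$ are arbitrary, and the order of the time is optimal. In particular, the stratified rest state has perturbations of size $\varepsilon$ in $H^s$, supported in the unit ball, that blow up by time $C\varepsilon^{-1}\log(1/\varepsilon)$. The proof uses the centrifugal instability of the vortex to start a cascade of short waves, whose errors are removed forward in time by means of a triangular structure in the phases of the last three waves.
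\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Perturbations of a linearly and stably stratified ideal fluid at rest are governed by the Boussinesq system
\begin{equation}\label{eq:BQ}
\begin{cases}
 \partial_t u+u\cdot\nabla u+\nabla p=\sigma Te_3,\\
 \partial_t T+u\cdot\nabla T=-\sigma u_3,\\
 \div u=0,
\end{cases}
\end{equation}
for a velocity $u:\R^+\times\R^3\to\R^3$ and a rescaled temperature $T:\R^+\times\R^3\to\R$. The buoyancy frequency $\sigma>0$ measures the strength of the stratification.

The linear part of \eqref{eq:BQ} is dispersive. Widmayer \cite{Wid} used this to show that, as $\sigma\to\infty$, solutions converge to a family of 2d Euler flows, one in each horizontal plane. The limit is globally regular, and Takada \cite{Tak} proved that the lifespan for \eqref{eq:BQ} tends to infinity with $\sigma$. With viscosity and diffusion, large $\sigma$ gives global solutions \cite{LT}. It is then natural to ask whether inviscid solutions with bounded data are also global once $\sigma$ is large and, if not, how long they live. We show that they need not be global, and that the gain in lifespan can be merely logarithmic.

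\subsection{Steady Vortices}
Let $r=|x_h|$, $z=x_3$ and $Jx=(-x_2,x_1,0)$. Every axisymmetric $\Omega\in C_c^\infty(\R^3)$ defines a smooth, compactly supported steady solution $U_\Omega=(u_\Omega,T_\Omega)$ of \eqref{eq:BQ}:
\begin{equation}\label{eq:vortex}
 u_\Omega=\Omega Jx,\qquad T_\Omega=\sigma^{-1}\partial_zq,\qquad p=q:=-\int_r^\infty\Omega^2(r',z)\,r'\,dr'.
\end{equation}
As $\sigma\to\infty$ it converges to $(u_\Omega,0)$, a steady state of the layered 2d Euler equations. We set
\begin{equation}\label{eq:gamma}
 \Phi:=r^{-3}\partial_r(r^2\Omega)^2=2\Omega(2\Omega+r\partial_r\Omega),\qquad \gamma:=\sqrt{-\min\Phi}.
\end{equation}
If $\Omega\not\equiv0$, then $(r^2\Omega)^2$ must decrease somewhere, so $\gamma>0$. This is Rayleigh's condition for centrifugal instability \cite{Ray}.

\subsection{Main Theorem}
\begin{thm}\label{thm:main}
There is an absolute constant $C_*$ with the following property. Let $\Omega\not\equiv0$ be smooth, axisymmetric and compactly supported in an open ball $B$ centered at the origin, and let $s\geq3$, $M\geq1$ be integers. For every sufficiently large $\sigma$ there are data $(u_0,T_0)\in C_c^\infty(B)$ with $\div u_0=0$ and
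\begin{equation}\label{eq:close}
 \norm{(u_0,T_0)-U_\Omega}_{H^s}\leq\sigma^{-M}
\end{equation}
whose solution to \eqref{eq:BQ} lies in $C([0,t^*),H^k)$ for all $k$ and blows up at a time
\begin{equation}\label{eq:time}
 t^*\in[t_1,t_1+1],\qquad t_1:=\gamma^{-1}(M+C_*s)\log\sigma .
\end{equation}
More precisely,
\begin{equation}\label{eq:blow}
 \limsup_{t\uparrow t^*}\norm{\curl u(t)}_{L^\infty}=\infty,\qquad\text{while}\qquad
 \sup_{t<t^*}\norm{(u,T)(t)-U_\Omega}_{L^2\cap L^\infty}\leq\sigma^{-1}.
\end{equation}
Conversely, every solution whose data satisfy \eqref{eq:close} exists in $H^s$ up to time $cM\log\sigma$, where $c=c(\Omega,s)>0$.
\end{thm}

If $(u,T)$ solves \eqref{eq:BQ}, then $\sigma^{-1}(u,T)(t/\sigma,x)$ solves it with $\sigma=1$. The theorem is therefore also a statement about small data.

\begin{cor}\label{cor:small}
Let $\sigma=1$ and let $s\geq3$ be an integer. Let $\mathcal T_s(\varepsilon)$ be the infimum of the lifespans of solutions with smooth data supported in the unit ball and of $H^s$ norm at most $\varepsilon$. For all small $\varepsilon$,
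\[
 c_s\,\varepsilon^{-1}\leq\mathcal T_s(\varepsilon)\leq C_s\,\varepsilon^{-1}\log(1/\varepsilon).
\]
\end{cor}

We comment on these results before describing the proof.

\subsubsection*{Comparison with Two Dimensions and with Rotation}
In two dimensions, localized perturbations of size $\varepsilon$ of the stratified rest state live for time $\varepsilon^{-4/3}$ \cite{EW}, and in fact for time $\varepsilon^{-2}$ \cite{JW}. Stability in three dimensions beyond the time scale $\varepsilon^{-1}$ is listed as an open problem in \cite{JW}. Corollary \ref{cor:small} shows that no power of $\varepsilon$ can be gained, even for mere existence. Rotation behaves in the opposite way: small, regular, localized solutions of the Euler--Coriolis system are global \cite{GPW,RT}.

\subsubsection*{Earlier Blow-Up Constructions}
The idea of a cascade in which each oscillatory layer amplifies the next is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Blow-up from smooth data for the unforced 3d Euler equations was obtained by OpenAI \cite{OAI} (see the exposition \cite{Zh}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. The unforced 2d Boussinesq system was treated by Chen, Hou and Xiang and by Shao, Wei and Zhang; see \cite{SWZ}, which describes these results and proves blow-up for axisymmetric Euler flows. These theorems do not concern small perturbations of a stable stratification.

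The amplification mechanism of Section \ref{sec:amp} is that of \cite{OAI,ABC}, which is based on Craik--Criminale waves \cite{CC}. We prove the version we need, in terms of particle displacements. Gevrey estimates for profiles appear in \cite{OAI,SWZ}, a Lagrangian formulation with phase variables in \cite{SWZ}, and the passing of residuals from one stage to the next in \cite{ABC}. The splitting of profiles into mean and oscillating parts is classical, see \cite{Che}.

The obstacle in our setting is the non-oscillating part of the error created by a wave. In \cite{OAI,ABC} it is removed through a two-point boundary value problem in time. That problem is coercive when the interval is short compared with the inverse square root of an upper bound for the pressure Hessian. Here the Hessian of the total pressure has an eigenvalue of size $\sigma^2$ during a time of order $\log\sigma$. We replace the boundary value problem by a forward construction that needs neither a sign condition nor a short interval.

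\subsubsection*{Scope}
The data in Theorem \ref{thm:main} depend on $\sigma$ and converge in $H^s$ to $(u_\Omega,0)$. We do not claim that the blow-up is stable. The logarithm is shown to be optimal near the vortices \eqref{eq:vortex}; for general data the logarithmic gap in Corollary \ref{cor:small} remains.

\begin{proof}[Outline of the proof of Theorem \ref{thm:main}]
The lower bounds follow from the energy estimate of Section \ref{sec:energy}. In Section \ref{sec:reform} we pass to Lagrangian variables, where a short wave is described by an ordinary differential equation. Section \ref{sec:amp} defines admissible waves and shows that each of them amplifies another one (Proposition \ref{prop:amp}). In Section \ref{sec:vortex} the centrifugal instability provides a first admissible wave. Its wave vector is so close to vertical that the stratification does not stop its growth.

In Section \ref{sec:approx} we add the waves one at a time and correct the errors (Proposition \ref{prop:stage}). The phases of the last three waves are kept as independent variables. The linearized equations are then triangular to leading order, and the shear of these waves does not enter the growth rate of the mean flow. The older waves are weak enough for a crude Gr\"onwall estimate. We pass to the limit in Section \ref{sec:limit}.
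\end{proof}

\subsection{Notation}
We write $(\nabla X)_{ij}=\partial_jX_i$ and $b\otimes m=bm^T$, and $\adj F$ is the adjugate matrix. A dot denotes $\partial_t$, and $[b]_l(t):=\sum_{i\leq l}|\partial_t^ib(t)|$. From Section \ref{sec:reform} on, $c$ and $C$ are absolute constants, and $Q$ is an absolute constant chosen after them and much larger. Implicit constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\Omega,s,M$, except in Sections \ref{sec:reform} and \ref{sec:amp}, where they are absolute. The parameter $\sigma$ is chosen last.

\section{Energy Estimates}\label{sec:energy}
We use the standard local theory: for $s\geq3$, divergence-free $H^s$ data give a unique solution in $C([0,t^*),H^s)$, which continues as long as its $H^s$ norm is bounded.

\begin{lemma}\label{lem:energy}
If $\sigma\geq1$ and $\norm{(u_0,T_0)-U_\Omega}_{H^s}\leq\delta<1$, the lifespan is at least $c(\Omega,s)\log(1/\delta)$. If $\Omega=0$, it is at least $c_s/\delta$.
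\end{lemma}

\begin{proof}
Let $w=(u,T)-U_\Omega$. The terms with a factor $\sigma$ are skew-symmetric in $H^s$. The usual commutator estimate therefore gives
\[
 \tfrac{d}{dt}\norm{w}_{H^s}\leq C_s\big(\norm{U_\Omega}_{H^{s+1}}+\norm{w}_{H^s}\big)\norm{w}_{H^s},
\]
and $\norm{U_\Omega}_{H^{s+1}}$ is bounded uniformly in $\sigma\geq1$.
\end{proof}

\section{A Lagrangian Reformulation}\label{sec:reform}
The total buoyancy $\rho=\sigma^2z+\sigma T$ is transported, and $\partial_tu+u\cdot\nabla u+\nabla\tilde p=\rho e_3$ with $\tilde p=p+\sigma^2z^2/2$. Let $X(t,a)$ be the position of the particle with label $a$, and $\rho_0(a)$ its buoyancy. We do not require $X(0,a)=a$. With
\[
 F:=\nabla X,\qquad A:=\ddot X-\rho_0e_3,\qquad H:=-F^{-T}(\nabla A)^T,
\]
the equations become
\begin{equation}\label{eq:Lag}
 \curl(F^TA)=0,\qquad\det F=1.
\end{equation}
For a solution, $H=(\nabla^2\tilde p)\circ X$. We call $(f,h)$ a \emph{residual} of $X$ if
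\[
 \curl(F^TA-f)=0,\qquad\det F=1+\div h.
\]
Thus $f$ may be changed by a curl-free field and $h$ by a divergence-free field. The antisymmetric part of $F^THF=-(\nabla A)^TF$ is given by $\curl(F^TA)=\curl f$. We associate with $X$ the operators
\[
 \cB\xi:=F^T\ddot\xi-(\nabla A)^T\xi=F^T(\ddot\xi+H\xi),\qquad\cC:=\adj F.
\]

\begin{lemma}\label{lem:res}
If $(f,h)$ is a residual of $X$, then a residual of $X+\xi$ is
\[
 \Big(f+\cB\xi+(\nabla\xi)^T\ddot\xi,\ \ h+\int_0^1\adj(F+\kappa\nabla\xi)\,\xi\,d\kappa\Big).
\]
\end{lemma}

\begin{proof}
Expand $(F+\nabla\xi)^T(A+\ddot\xi)$ and use $(\nabla\xi)^TA=\nabla(\xi\cdot A)-(\nabla A)^T\xi$. For the second component, Piola's identity gives $\partial_\kappa\det(F+\kappa\nabla\xi)=\div(\adj(F+\kappa\nabla\xi)\xi)$.
\end{proof}

We will also use that $\adj(F+\kappa\,b\otimes m)$ is affine in $\kappa$ and that, by Cramer's rule,
\begin{equation}\label{eq:adj}
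 \adj(F+\kappa\,b\otimes m)\,b=(\adj F)\,b,\qquad m^T\adj(F+\kappa\,b\otimes m)=m^T\adj F.
\end{equation}

\subsection{The Amplitude Equation}
A displacement $\lambda^{-1}b\sin(\lambda m\cdot a)$ with large $\lambda$ solves the equations to leading order if, with $k=F^{-T}m$,
\begin{equation}\label{eq:wave}
 \ddot b+Hb+\pi k=0,\qquad k\cdot b=0.
\end{equation}
The multiplier $\pi$ is determined by
\begin{equation}\label{eq:pi}
 \pi|k|^2=2\dot k\cdot\dot b+\ddot k\cdot b-k\cdot Hb.
\end{equation}
Given $K\geq2$ and a bounded function $\mu\geq0$, we say that a pair $(k,H)$ has \emph{growth $(K,\mu)$} on an interval if all solutions of \eqref{eq:wave} satisfy
\[
 [b]_1(t)\leq K\,\mathsf e(t,t')\,[b]_1(t')\quad\text{for all }t,t',\qquad\text{where }\mathsf e(t,t'):=\exp\Big|\int_{t'}^t\mu\Big|.
\]

\begin{lemma}\label{lem:ode}
Let $(k,H)$ have growth $(K,\mu)$ on an interval of length at most $K$, and let $[k]_2,|k|^{-1},|H|\leq K$.
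\begin{enumerate}
\item If $\ddot b+Hb+\pi k=f$ and $k\cdot b=h$, then with $g=|f|+[h]_2$,
\[
 [b]_2(t)\leq K^C\Big(\mathsf e(t,t')[b]_1(t')+g(t)+\Big|\int_{t'}^t\mathsf e(t,t'')g(t'')\,dt''\Big|\Big).
\]
\item If $[\tilde k-k]_2+|\tilde H-H|\leq\delta\leq K^{-C}$, then $(\tilde k,\tilde H)$ has growth $(K^C,\mu)$, and solutions $b,\tilde b$ for the two pairs satisfy
\[
 [\tilde b-b]_2(t)\leq K^C\mathsf e(t,t')\big([\tilde b-b]_1(t')+\delta[\tilde b]_1(t')\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Subtracting $hk/|k|^2$ reduces (1) to $h=0$. Duhamel's formula then superposes the solutions of \eqref{eq:wave} which, at time $t''$, vanish and have as derivative the projection of $f(t'')$ onto $k^\perp$. The second derivative is read off from the equation.

In (2), $\tilde b$ solves the problem in (1) with $f=(H-\tilde H)\tilde b+\tilde\pi(k-\tilde k)$ and $h=(k-\tilde k)\cdot\tilde b$, so $g\leq K^C\delta[\tilde b]_2$. This term can be absorbed in $\sup_t[\tilde b]_2(t)/\mathsf e(t,t')$. A second application of (1), to $\tilde b-b$, gives the last bound.
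\end{proof}

\subsection{Profiles and Gevrey Norms}
A \emph{profile} is a function of $t$, $a$ and at most three phases $\varphi_j\in\TT=\R/2\pi\mathbb Z$. Each phase comes with a frequency $\lambda_j\geq1$ and a constant unit vector $m_j$. On profiles, $\nabla$, $\div$ and $\curl$ are formed with
\[
 \nabla=\nabla_a+\sum_j\lambda_jm_j\partial_{\varphi_j}.
\]
The identities above remain valid. For a fixed point $a_*$, we \emph{eliminate} the phase $\varphi_j$ by substituting $\varphi_j=\lambda_jm_j\cdot(a-a_*)$. This commutes with $\nabla$ and so maps residuals to residuals.

Let $\partial^\alpha$ denote plain derivatives in $(a,\varphi)$, without frequencies. For $0\leq\varrho\leq1$ and a weight $W(t)>0$ put
\[
 \norm{g}_{\varrho,W}:=\sum_\alpha\frac{\varrho^{|\alpha|}}{(\alpha!)^2}\,\sup_t\frac1{W(t)}\sum_{i\leq l}\frac1{i!}\norm{\partial_t^i\partial^\alpha g(t)}_{L^2}.
\]
We write $|g|_\varrho$ for the same expression with $L^\infty$ in place of $L^2$ and $W=1$. We take $l=1$ for first components $f$ of residuals and for the coefficients of $\cB$, and $l=3$ otherwise. These norms have three elementary properties.
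\begin{itemize}
\item[(G1)] $\norm{g\tilde g}_{\varrho,W}\leq|g|_\varrho\norm{\tilde g}_{\varrho,W}$ and $|g\tilde g|_\varrho\leq|g|_\varrho|\tilde g|_\varrho$.
\item[(G2)] If $\varrho'<\varrho$ and $W\leq1$, then $\norm{\partial g}_{\varrho',W}+|g|_{\varrho'}+|\partial g|_{\varrho'}\lesssim(\varrho-\varrho')^{-C}\norm{g}_{\varrho,W}$.
\item[(G3)] If $g^\flat$ results from eliminating $\varphi_j$ and $\varrho'\leq c\varrho/\lambda_j$, then $|g^\flat|_{\varrho'}\leq2|g|_\varrho$ and $\norm{g^\flat}_{\varrho',W}\lesssim\varrho^{-1}\norm{g}_{\varrho,W}$.
\end{itemize}
The first is Leibniz' rule. The second follows by shifting $\alpha$ and by Sobolev embedding. The third follows from the chain rule, the bound $|\alpha|!\leq6^{|\alpha|}\alpha!$ and the embedding $H^1(\TT)\subset L^\infty(\TT)$.

\subsection{The Linear Problem}
All corrections will come from the problem
\begin{equation}\label{eq:LP}
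 \Pi(\cB\xi+f)=0,\qquad\eta:=\cC\xi+h=\Pi\eta,\qquad\eta(\tin)=\dot\eta(\tin)=0.
\end{equation}
In the \emph{mean problem}, $\Pi$ is the Leray projection on $\R^3$. In the \emph{transverse problem}, $\Pi$ is the orthogonal projection of $\R^3$ onto $m^\perp$, applied pointwise. The latter is the equation of Lemma \ref{lem:ode}(1) at each point, with $k=F^{-T}m$, force $-F^{-T}f$ and constraint $k\cdot\xi=-m\cdot h/\det F$. In particular it preserves supports.

Suppose that $|\det F-1|\leq\frac12$ and that $|F|_0,|\nabla\rho_0|_0\leq K$. After inserting $\xi=\cC^{-1}(\eta-h)$, the coefficient of $\ddot\eta$ is $\Pi(F^TF/\det F)\Pi$, which is bounded below by $K^{-C}$ on $\Pi L^2$. So \eqref{eq:LP} is a linear differential equation in $\Pi L^2$ with coefficients of norm at most $K^C$. For smooth coefficients with bounded derivatives it is also one in every $\Pi H^k$. It has a unique solution, and Gr\"onwall's inequality gives
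\begin{equation}\label{eq:crude}
 \norm{\xi}_{0,W}\leq K^C\norm{(f,h)}_{0,W}\qquad\text{if }\tin=0\text{ and }\dot W/W\geq K^C.
\end{equation}
Here and below, the second and third time derivatives are estimated from the equation.

\begin{lemma}\label{lem:gevrey}
Let $\Lambda$ be large and $|\cB|_{1/\Lambda},|\cC|_{1/\Lambda}\leq\Lambda$. Suppose that solutions of \eqref{eq:LP} satisfy $\norm{\xi}_{0,W}\leq\Lambda\norm{(f,h)}_{0,W}$ for all data or, in the transverse problem, for all data supported in a given closed set. Then for such data
\[
 \norm{\xi}_{\varrho,W}\leq2\Lambda\norm{(f,h)}_{\varrho,W},\qquad\varrho\leq\Lambda^{-4}.
\]
\end{lemma}

\begin{proof}
As $\Pi$ commutes with derivatives, $\partial^\alpha\xi$ solves \eqref{eq:LP} with data $\partial^\alpha f+[\partial^\alpha,\cB]\xi$ and $\partial^\alpha h+[\partial^\alpha,\cC]\xi$. Apply the assumed estimate and sum over $|\alpha|\leq N$ with the Gevrey weights. In the commutators at least one derivative falls on a coefficient, which gains a factor $\varrho\Lambda$. They therefore contribute at most $C\varrho\Lambda^3$ times the truncated norm of $\xi$. Absorb this and let $N\to\infty$.
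\end{proof}

\section{Amplification of Short Waves}\label{sec:amp}
In this section all quantities are functions of time only.

\begin{defn}\label{def:adm}
Let $F,H$ be matrix functions on $[0,S]$ with $|\det F-1|\leq\frac12$. Let $m$ be a unit vector, $k=F^{-T}m$, let $(b,\pi)$ solve \eqref{eq:wave}, and put $\eta=F^{-1}b\in m^\perp$. We call this a \emph{$K$-admissible wave} on $(F,H)$ if there are a bounded $\mu\geq0$, times $t_0\in[1,S-1/K]$ and $\tin\in[0,t_0]$, and a vector $w$ such that:
\begin{itemize}
\item[(A1)] $S$, $[F]_3$, $[H]_1$, $[b]_3$ and $[\pi]_1$ are at most $K$.
\item[(A2)] $(k,H)$ has growth $(K,\mu)$, and $[b]_1(\tin)\leq K\exp(-\int_{\tin}^S\mu)$.
\item[(A3)] At time $t_0$ we have $\pi|k|^2=-1$, $|\dot\eta|\geq1/K$ and $w\cdot\dot\eta=0$, and $F^{-T}w$ is a unit vector orthogonal to $k$.
\item[(A4)] The function $D(t):=w\cdot(\eta(t_0)-\eta(t))$ satisfies $|D(t)|\geq(t-t_0)^2/K$ on $[0,t_0]$, and $\beta:=|k(t_0)|\ddot D(t_0)\geq1/K$.
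\end{itemize}
\end{defn}

Condition (A4) says that the past of the plane curve $\eta$ avoids its tangent line at $t_0$. The number $\beta$ measures the curvature there. A small $\beta$ produces a large amplification.

\begin{prop}\label{prop:amp}
There are absolute constants $C_0\geq3$ and $\beta_0>0$ such that the following holds for all large $Q$. Given a $K$-admissible wave with $\beta\leq\beta_0$, set $L=K^Q$ and $R=L^Q$, and assume
\begin{equation}\label{eq:hist}
 \log R+\int_0^S\mu\leq\beta^{-1/8}.
\end{equation}
Let $F^+,H^+$ satisfy $|\det F^+-1|\leq\frac12$ and
\begin{equation}\label{eq:plus}
 [F^+-F-Rb\otimes m]_3+[H^+-H-R\pi k\otimes k]_1\leq R^{-20}.
\end{equation}
Then there is an $R^{C_0}$-admissible wave on $(F^+,H^+)$ with $\beta^+\leq1/L$, with times
\[
 \tin^+=t_0-2LR^{-1/2},\qquad t_0^+=t_0+LR^{-1/2},\qquad S^+=t_0+2LR^{-1/2}\leq S,
\]
and with a rate $\mu^+$ satisfying
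\begin{equation}\label{eq:rates}
 \int_0^{\tin^+}\mu^+\leq\beta^{-1/8},\qquad\int_{t_0}^{S^+}\mu^+\geq c\beta^{-1/2},\qquad\int_0^{S^+}\mu^+\leq K^2.
\end{equation}
\end{prop}

\begin{proof}
We write $o(1)$ for quantities that tend to zero with $\beta$. Note that $K\geq1/\beta$. Since $k\cdot b=0$, the inverse of $F+Rb\otimes m$ is $F^{-1}-R\eta\otimes k$. Hence, for any constant vector $\zeta$ with $|\zeta|\leq K^C$,
\begin{equation}\label{eq:covec}
 (F^+)^{-T}\big(\zeta+R(\zeta\cdot\eta(t_0))m\big)=F^{-T}\zeta+R\,\zeta\cdot(\eta(t_0)-\eta)\,k+O(R^{-10})\quad\text{in }C^3.
\end{equation}
We choose $m^+=w+R(w\cdot\eta(t_0))m$ and normalize it at the end. Then $K^{-C}\leq|m^+|\leq R^2$ and
\begin{equation}\label{eq:kplus}
 k^+=F^{-T}w+RDk+O(R^{-10}).
\end{equation}

Let $\tau=\sqrt R\,(t-t_0)$, and denote $\partial_\tau$ by a prime. Let $E_1=k/|k|$ and $E_2=F^{-T}w$, both taken at $t_0$, and $E_3=E_1\times E_2$. For $|\tau|\leq2L$, Taylor's formula gives
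\begin{equation}\label{eq:window}
 k^+=E_2+PE_1+O(R^{-1/3})\ \text{ in }C^2_\tau,\qquad R^{-1}H^+=-E_1\otimes E_1+O(R^{-1/3}),
\end{equation}
where $P:=\beta\tau^2/2$.

\step{The Model Equation}
Without the errors in \eqref{eq:window}, the solutions of \eqref{eq:wave} in the time $\tau$ are $y(E_1-PE_2)+\tilde yE_3$, where $\tilde y''=0$ and $y''+P(Py)''=y$. With $x:=\beta\tau/2$, the last equation reads
\begin{equation}\label{eq:model}
 ((1+P^2)y')'=(1-2x^2)y.
\end{equation}
Put $r=y'/y$ and write $(1+P^2)r=P(1-x)+d$. Using $P=\tau x$ and $P'=2x$, we find that \eqref{eq:model} is equivalent to
\[
 d'=\frac{(1-x)^2-2P(1-x)d-d^2}{1+P^2}.
\]
We take $d(-2L)=0$, so that $d\geq0$. The source $(1-x)^2/(1+P^2)$ has integral $O(\beta^{-1/2})$ over $\R$. The coefficient of $d$ is nonpositive for $x\leq1$ and at most $2/\tau$ for $x\geq1$. Therefore $d$ exists on $[-2L,2L]$, and
\[
 0\leq d\lesssim\beta^{-1/2}\max(1,x^2)\leq\beta^{-1/2}(1+\beta P).
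\]
Let $y=\exp\int_L^\tau r$. We have $r\geq0$ for $x\leq1$ and $r\geq-1/\tau$ for $x\geq1$. With $\tau_0=2\beta^{-1/2}$ we also have $2\leq P\leq8$ on $[\tau_0,2\tau_0]$. Together with the bound for $d$ this gives $|r|\leq L$ and
\begin{equation}\label{eq:r}
 \int r_-\leq\log L,\qquad\int r_+\lesssim\beta^{-1}+\log L,\qquad\int_{\tau_0}^{2\tau_0}r\geq c\beta^{-1/2}.
\end{equation}
On $[L/2,2L]$ we have $d=o(1)P$ and $r=-(1+o(1))/\tau$. Finally, for $V=1/y$, equation \eqref{eq:model} yields
\begin{equation}\label{eq:convex}
 (1+P^2)\frac{V''}{V}=\frac{2(P+d)^2+2x^2}{1+P^2}-1.
\end{equation}
The right side is at least $\frac12$ for $\tau\geq\tau_0$, and equals $1+o(1)$ at $\tau=L$.

By \eqref{eq:r}, for $\tau_1\leq\tau_2$ the ratio $y(\tau_2)/y(\tau_1)$ is within a factor $L$ of $\exp\int_{\tau_1}^{\tau_2}r_+$. A second solution of \eqref{eq:model} is $y\int(1+P^2)^{-1}y^{-2}$. Starting this integral at the time where the data are given, we see that the model has growth $(L^C,r_+)$.

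\step{The Interval $|\tau|\leq2L$}
By Lemma \ref{lem:ode}(2), the true equation also has growth $(L^C,r_+)$ in the time $\tau$. Let $b^+$ be its solution whose $E_1$ and $E_3$ components have the Cauchy data of $y$ and $0$ at $\tau=-2L$. The same lemma gives
\begin{equation}\label{eq:bplus}
 \sum_{i\leq2}\big|\partial_\tau^i\big(b^+-y(E_1-PE_2)\big)\big|\leq R^{-1/4}y.
\end{equation}
In particular, by \eqref{eq:pi}, at $\tau=L$ we have
\begin{equation}\label{eq:piplus}
 \pi^+|k^+|^2=R\,(P+2P'r+P''+o(1))=(1+o(1))RP(L).
\end{equation}

\step{Earlier Times}
For $t\leq\tin^+$, use (A4) and \eqref{eq:kplus} to write $k^+=RD(k+e)$ with $e=(F^{-T}w+O(R^{-10}))/(RD)$. If $\tilde b\perp k+e$, then $(k\cdot\tilde b)k$ and $(e\cdot\tilde b)e$ differ by a multiple of $k+e$. So the pair $(k^+,H^+)$ has the same solutions $\tilde b$ as
\begin{equation}\label{eq:equiv}
 \big(k+e,\ H+R\pi\,e\otimes e+O(R^{-20})\big).
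\end{equation}
For $t\leq t_0-1/L$, this pair is within $L^C/R$ of $(k,H)$ in the sense of Lemma \ref{lem:ode}(2). It thus has growth $(K^C,\mu)$ there.

In the remaining range, $\theta:=t_0-t$ lies in $[2LR^{-1/2},1/L]$. From $|D|\geq\theta^2/K$ and $|\dot D|\leq K^C\theta$ we get
\[
 |\partial_t^ie|\leq K^CR^{-1}\theta^{-2-i}\leq K^CL^{-2}\theta^{-i}\quad(i\leq2),\qquad R|\pi||e|^2\leq K^C(L\theta)^{-2}.
\]
Since $L\theta\leq1$, formula \eqref{eq:pi} for the pair \eqref{eq:equiv} gives $|\partial_t^2\tilde b|\leq\theta^{-1}|\partial_t\tilde b|+\theta^{-2}|\tilde b|$. Hence $\theta^{-1}|\tilde b|+|\partial_t\tilde b|$ changes by at most a factor $R^C$ in this range.

It follows that $(k^+,H^+)$ has growth $(R^C,\mu^+)$ on $[0,S^+]$, where $\mu^+$ equals $\mu$, $0$ and $\sqrt R\,r_+$ on the three successive intervals. Now \eqref{eq:hist} and \eqref{eq:r} give \eqref{eq:rates}. Together with \eqref{eq:bplus} they also give
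\begin{equation}\label{eq:past}
 [b^+]_1(\tin^+)\leq R^C\exp\Big(-\int_{\tin^+}^{S^+}\mu^+\Big),\qquad[b^+]_1\leq e^{-c\beta^{-1/2}}\ \text{ whenever }t\geq0,\ \tau\leq\tau_0.
\end{equation}
As $y\leq L$, the equation shows that $[b^+]_3+[\pi^+]_1\leq R^C$ on $[0,S^+]$.

\step{The New Tangent Line}
Let $\eta^+=(F^+)^{-1}b^+$. Apply \eqref{eq:covec} with $\zeta=m/|k|$ and with $\zeta=-\dot\eta/(\sqrt R\,|k||\dot\eta|^2)$, both taken at $t_0$. This produces constant vectors $w_1,w_2$ of length at most $R$ such that
\[
 (F^+)^{-T}w_1=E_1+O(R^{-1/3}),\qquad(F^+)^{-T}w_2=\tau E_1+O(R^{-1/3})
\]
in $C^2_\tau([-2L,2L])$. By \eqref{eq:bplus}, $w_1\cdot\eta^+$ and $w_2\cdot\eta^+$ are within $R^{-1/5}$ of $y$ and $\tau y$ in this space. In particular $|\dot\eta^+(t_0^+)|\geq R^{-C}$.

Let $g=(\kappa+\tau)y$ with $\kappa=-L-1/r(L)$. Then $g'(L)=0$, $g(L)=(1+o(1))L$, and
\begin{equation}\label{eq:g}
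 g(L)-g(\tau)=g(L)\,y(\tau)\big(V(\tau)-V(L)-V'(L)(\tau-L)\big).
\end{equation}
By \eqref{eq:convex}, this is at least $L^{-C}(L-\tau)^2$ on $[L/2,L]$. Next, $(V^2g')'=-(\kappa+\tau)V''$, so $g$ is nondecreasing on the part of $[\tau_0,L]$ where it is positive. After increasing $C$, the lower bound therefore holds on all of $[\tau_0,L]$.

Choose $\tilde\kappa=\kappa+O(R^{-1/6})$ such that $\tilde g:=(\tilde\kappa w_1+w_2)\cdot\eta^+$ has $\tilde g'(L)=0$. Then $|\tilde g''-g''|\leq R^{-1/7}$, and Taylor's formula at $L$ transfers the lower bound to $\tilde g$. For $\tau\leq\tau_0$ we have $|\tilde g|\leq1$ by \eqref{eq:past}. Altogether,
\begin{equation}\label{eq:newD}
 \tilde g(L)-\tilde g(\tau)\geq R^{-C}(t-t_0^+)^2\qquad\text{for }0\leq t\leq t_0^+.
\end{equation}

Define $w^+=z_1(\tilde\kappa w_1+w_2)+z_2m^+$, with $z_1>0$ and $z_2$ such that $(F^+)^{-T}w^+$ is a unit vector orthogonal to $k^+$ at $t_0^+$. At that time $(F^+)^{-T}(\tilde\kappa w_1+w_2)=g(L)E_1+O(R^{-1/7})$. So $z_1=(1+o(1))\sqrt{1+P(L)^2}/g(L)$ by \eqref{eq:window}. Since $D^+=z_1(\tilde g(L)-\tilde g)$, formulas \eqref{eq:g} and \eqref{eq:convex} give
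\[
 |k^+(t_0^+)|\,\ddot D^+(t_0^+)=(1+o(1))R.
\]
We now divide $(b^+,\pi^+)$ by the negative of the number \eqref{eq:piplus} and reverse the sign of $w^+$. Then (A3) holds, and
\[
 \beta^+=\frac{1+o(1)}{P(L)}=\frac{2+o(1)}{\beta L^2}\in[L^{-2},L^{-1}].
\]
Finally, replace $(m^+,b^+,\pi^+)$ by $(m^+/|m^+|,\,|m^+|b^+,\,|m^+|^2\pi^+)$. This changes neither $\pi^+|k^+|^2$ nor $\beta^+$. Both normalizations cost only factors $R^C$, so (A1), (A2) and, by \eqref{eq:newD}, (A4) hold with a constant $R^{C_0}$.
\end{proof}

\section{Centrifugal Instability of the Vortex}\label{sec:vortex}
Fix a point $a_*=(r_*,0,z_*)$ where $\Phi=-\gamma^2$. We have $r_*>0$, because $\Phi\geq0$ on the axis. We first convolve $\Omega$ at scale $1/\sigma$ with a radial, compactly supported Gevrey-2 kernel of integral one whose moments of orders $1$ to $M+2$ vanish. This changes $\Omega$ and $U_\Omega$ by $O(\sigma^{-M-3})$ in each $C^k$, and keeps their supports in $B$. Until the last paragraph of Section \ref{sec:limit}, $\Omega$ denotes the mollified function, while $a_*$ and $\gamma$ keep their values.

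Let $\tilde p=q+\sigma^2z^2/2$. In the frame $(e_r,e_\theta,e_3)$,
\begin{equation}\label{eq:Gamma}
 \Gamma:=\nabla^2\tilde p-3\Omega^2J^2=\begin{pmatrix}\Phi&0&q_{rz}\\0&4\Omega^2&0\\q_{rz}&0&\sigma^2+q_{zz}\end{pmatrix}\geq-\gamma^2-O(\sigma^{-2}).
\end{equation}
We label the particles so that the surfaces $a_3=\text{const}$ are slightly conical near $r=r_*$. Let $\alpha=\sigma^{-3/2}$, and fix a Gevrey-2 function $\psi\in C_c^\infty(0,\infty)$ with $\psi(r_*)=0$ and $\psi'(r_*)=1$. Set
\[
 x=\Psi(a):=a-\alpha\psi(|a_h|)e_3,\qquad\cR:=e^{t\Omega(x)J},\qquad X^0:=\cR x,\qquad\rho_0:=\partial_z\tilde p(x).
\]
This solves \eqref{eq:Lag}, and $\rho_0$ is fixed from now on. With $G=\nabla\Psi$ and $\Sigma=I+t\,Jx\otimes\nabla\Omega(x)$ we have $F^0=\cR\Sigma G$ and $H^0=\cR\nabla^2\tilde p(x)\cR^T$. Consequently,
\begin{equation}\label{eq:rot}
 (\partial_t^2+H^0)\cR\zeta=\cR\big(\ddot\zeta+2\Omega J\dot\zeta+(\Gamma+4\Omega^2J^2)\zeta\big).
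\end{equation}
We work on $[0,S_1]$, where $S_1=t_1+1\lesssim\log\sigma$. Gevrey classes are closed under composition, and $q=-\int_{x_1}^\infty y\,\Omega^2(y,x_2,x_3)\,dy$. Hence $\nabla\rho_0$ and all the matrices just introduced are bounded by $\sigma^C$ in the norm $|\cdot|_{\sigma^{-C}}$.

\subsection{The First Wave}
\begin{lemma}\label{lem:first}
At the label $a_*$ there is a $\sigma^C$-admissible wave on $(F^0,H^0)$ with $m=e_3$, $\mu=\gamma$, $\tin=0$, $t_0=t_1$, $S=S_1$ and $\beta\asymp\sigma^{-1/2}$.
\end{lemma}

\begin{proof}
Here $k=\cR k_0$ with $k_0=e_3+\alpha e_1$. The plane $k_0^\perp$ is spanned by $e=e_1-\alpha e_3$ and $e_2$. For $b=\cR(ye+\tilde ye_2)$, equation \eqref{eq:wave} becomes, by \eqref{eq:rot},
\[
 \partial_t\tilde y+2\Omega y=\kappa,\qquad|e|^2\ddot y+(e\cdot\Gamma e)y=2\Omega\kappa,
\]
with a constant $\kappa$. By \eqref{eq:Gamma}, $\gamma_1^2:=-e\cdot\Gamma e/|e|^2=\gamma^2+O(\sigma^{-1})$. So the pair has growth $(\sigma^C,\gamma)$ on $[0,S_1]$.

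With $\theta=t-t_1$, take $y=y_0e^{\gamma_1\theta}$ and $\tilde y=-2\Omega y/\gamma_1$. Then $\pi|k|^2=-(k_0\cdot\Gamma e)y=(\sigma^{1/2}+O(1))y$. We choose $y_0$, of size $\sigma^{-1/2}$, so that this equals $-1$ at $t_1$. Conditions (A1) and (A2) follow. Moreover,
\[
 F^0(t_1)\eta(t)=y_0e^{\gamma_1\theta}\,\cR(t_1)(v_0+\theta v_1),\qquad v_0=e-\frac{2\Omega}{\gamma_1}e_2,\qquad v_1=-r_*(e\cdot\nabla\Omega)e_2.
\]
Since $\Phi(a_*)<0$, we have $|\partial_r\Omega(a_*)|\gtrsim1$. Thus $v_0,v_1$ form a basis of $k_0^\perp$, uniformly in $\sigma$. Let $\ell\in k_0^\perp$ be a unit vector orthogonal to $\gamma_1v_0+v_1$, so that $|\ell\cdot v_0|\asymp1$. With $w=F^0(t_1)^T\cR(t_1)\ell$, condition (A3) holds and
\[
 D=y_0(\ell\cdot v_0)\big(1-e^{\gamma_1\theta}(1-\gamma_1\theta)\big).
\]
The last factor is $\gtrsim\min(\theta^2,1)$ for $\theta\leq0$, and its second derivative at $0$ is $\gamma_1^2$. For the right sign of $\ell$, this gives (A4) and $\beta\asymp\sigma^{-1/2}$.
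\end{proof}

\subsection{The Mean Problem}
The first two waves need better estimates for the mean problem than \eqref{eq:crude}. A vector field is called axisymmetric if it commutes with rotations about the vertical axis.

\begin{lemma}\label{lem:mean}
Consider the mean problem for $X^0$ with $\tin=0$, and let $\varrho\leq\sigma^{-C}$.
\begin{enumerate}
\item If $\dot W/W\geq\norm{\nabla u_\Omega}_{L^\infty}+\norm{\nabla T_\Omega}_{L^\infty}$, then $\norm{\xi}_{\varrho,W}\leq\sigma^C\norm{(f,h)}_{\varrho,W}$.
\item If $\dot W/W\geq\gamma$ and $f,h$ are axisymmetric, then the first two equations of \eqref{eq:LP} have an axisymmetric solution with the same bound, for which $(\xi,\dot\xi)(0)$ vanishes wherever $(h,\dot h)(0)$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $F=F^0$ and $H=H^0$, so that $\ddot F+HF=e_3\otimes\nabla\rho_0$. Put $v=F\dot\eta$ and $\vartheta=-\sigma^{-1}\nabla\rho_0\cdot\eta$. Then
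\[
 \Pi F^T\big(\dot v+(\nabla u_\Omega)v-\sigma\vartheta e_3\big)=\Pi(\cB(Fh)-f),\qquad\dot\vartheta=-\sigma v_3-\nabla T_\Omega\cdot v,
\]
with coefficients evaluated at $X^0$. Test these equations with $\dot\eta$ and $\vartheta$. The terms with $\sigma$ cancel, and Gr\"onwall's inequality gives the bound for $\varrho=0$. Lemma \ref{lem:gevrey} extends it to $\varrho\leq\sigma^{-C}$.

(2) Split each axisymmetric field into its poloidal part (superscript $p$) and its azimuthal part (superscript $\theta$). These are its even and odd parts under the reflection $x_2\mapsto-x_2$, so the splitting is bounded in our norms. Put $\tilde f=\cR^TF^{-T}f$. Let $\zeta^p$ solve \eqref{eq:LP} with $\cB,\cC,f,h$ replaced by
\[
 G^T(\partial_t^2+\Gamma),\qquad G^{-1},\qquad G^T\Big(\tilde f^p-2\Omega J\int_0^t\tilde f^\theta\Big),\qquad h^p.
\]
For arbitrary data, this auxiliary problem is an equation for $G\eta$ in the fixed Hilbert space $G\Pi L^2$. Its operator is $\partial_t^2$ plus the compression of $\Gamma$ to that space. By \eqref{eq:Gamma} and the spectral theorem, its propagator is bounded by $\sigma^Ce^{\gamma t}$ on $[0,S_1]$. The proof of Lemma \ref{lem:gevrey} applies and gives the Gevrey bound for $\zeta^p$. By uniqueness, $\zeta^p$ is axisymmetric and poloidal.

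Define $\zeta^\theta$ by $\dot\zeta^\theta=-2\Omega J\zeta^p-\int_0^t\tilde f^\theta$ and $\zeta^\theta(0)=0$, and set $\xi=\cR(\zeta^p+\zeta^\theta)$. By \eqref{eq:rot},
\[
 \cB\xi+f=G^T\Sigma^T\Big(\ddot\zeta^p+\Gamma\zeta^p+\tilde f^p-2\Omega J\int_0^t\tilde f^\theta\Big).
\]
This is curl-free, since $\Sigma^T$ fixes poloidal vectors. The field $\cC\xi+h$ differs from $G^{-1}\zeta^p+h^p$ by an axisymmetric azimuthal field, so it is divergence-free. The claim about $t=0$ is clear from the construction.
\end{proof}

\section{Construction of Approximate Solutions}\label{sec:approx}
\subsection{Parameters and Inductive Statement}
Let $K_1$ be an absolute power of $\sigma$ that dominates all the bounds $\sigma^C$ of Section \ref{sec:vortex}. Put $R_n=K_n^{Q^2}$ and $K_{n+1}=R_n^{C_0}$. Wave number $n$ will be $K_n$-admissible. We denote its data by $m_n,b_n,\mu_n,\beta_n,S_n$, and its time $t_0$ by $t_n$. Wave $1$ is that of Lemma \ref{lem:first}, and wave $n+1$ will come from wave $n$ through Proposition \ref{prop:amp}. Thus
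\[
 \beta_1\asymp\sigma^{-1/2},\qquad K_{n+1}^{-1}\leq\beta_{n+1}\leq K_n^{-Q},\qquad\int_0^{S_{n+1}}\mu_{n+1}\leq K_n^2.
\]
We define
\[
 \lambda_j=1\ \ (j\leq0),\qquad\lambda_1=K_5,\qquad\lambda_{n+1}=\exp(\beta_n^{-1/4}),\qquad\Lambda_n=K_{n+1}\lambda_{n-3}^2.
\]
An index $j\geq1$ is \emph{active} at stage $n$ if $n-2\leq j\leq n$. For large $\sigma$ and all $n\geq1$,
\begin{gather}
 \lambda_n\geq\lambda_{n-1}^Q,\qquad\lambda_j\geq\Lambda_n^Q\ \text{ for active }j,\qquad\Lambda_n^{Q/2}\lambda_{n-2}\leq\Lambda_{n+1},\label{eq:P1}\\
 \log R_n+\int_0^{S_n}\mu_n\leq\beta_n^{-1/8}.\label{eq:P2}
\end{gather}
Indeed, $\lambda_1\geq K_4^Q$ is a power of $\sigma$, while $\log\lambda_2\asymp\sigma^{1/8}$ and $\int\mu_1\lesssim\log\sigma$. For the later indices use $\log\lambda_{j+1}\leq K_j$, $\log\lambda_{j+2}\geq K_j^{Q/4}$ and $\log K_{j+1}=C_0Q^2\log K_j$.

Profiles at stage $n$ depend on the active phases. On passing to stage $n+1$ we eliminate $\varphi_{n-2}$, if present, from all profiles and sets, without changing their names. The \emph{center} is the point $a=a_*$, $\varphi=0$; values there are unaffected by elimination.

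Wave $j$ will be supported in a closed set $\cO_j$ in the variables $a$ and $\varphi_i$, $i<j$. These sets are nested, $\cO_j\subset\cO_{j-1}\times\TT$. A profile is \emph{localized} if, for each active $j$, it does not depend on the phases $\varphi_i$, $i\geq j$, outside $\cO_j$. Sums, products and derivatives of localized profiles are localized.

\begin{prop}\label{prop:stage}
There is an absolute constant $C_1$ such that the following holds for all $n\geq1$, with $\varrho_n=\Lambda_n^{-C_1}$. There are a weight $W_n(t)=\exp(-\int_t^{S_n}\nu_n)$ with $\nu_n\geq\mu_n$, and a localized profile
\[
 X^n=X^{n-1}+\lambda_n^{-1}\bb_n\sin\varphi_n+\xi^n\qquad\text{on }[0,S_n]
\]
with a localized residual $(f^n,h^n)$, such that:
\begin{enumerate}
\item At each point of $\cO_n$, the pair $((F^{n-1})^{-T}m_n,H^{n-1})$ has growth $(K_n^C,\mu_n)$. The profile $\bb_n$ does not depend on $\varphi_n$, is supported in $\cO_n$, and equals $R_nb_n$ at the center.
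\item $|\bb_n|_0\leq R_n^2$, $\norm{\bb_n}_{\varrho_n,1}\leq\varrho_n^{-1}$, $\norm{\bb_n}_{\varrho_n,W_n}\leq\lambda_n$ and $\norm{\xi^n}_{\varrho_n,W_n}\leq\lambda_n^{-3/2}$.
\item $\norm{(f^n,h^n)}_{\varrho_n,W_n}\leq\exp(-K_{n+1}^2)$.
\item At $t=0$, the profiles $X^n-X^0$ and $h^n$ and their first time derivatives vanish for $a\notin\cO_1$.
\item Wave $n$ is $K_n$-admissible on the central values of $(F^{n-1},H^{n-1})$. The central values of $(F^n,H^n)$ satisfy the hypotheses on $(F^+,H^+)$ in Proposition \ref{prop:amp}.
\end{enumerate}
\end{prop}

\subsection{Components of a Profile}
Averaging successively over the active phases, starting from the last, decomposes any profile as $V=V_*+\sum_jV_j$. The mean $V_*$ contains no phase. The \emph{component} $V_j$ does not depend on $\varphi_i$ for $i>j$ and has zero average in $\varphi_j$. A profile is localized exactly when each $V_j$ is supported in $\cO_j$.

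Let $\nabla_{<j}$ be the part of $\nabla$ that involves $a$ and the phases before $\varphi_j$, and let $\partial_j^{-1}$ be the primitive in $\varphi_j$ with zero average. If $V_j=m_jv$, then
\begin{equation}\label{eq:grad}
 V_j=\lambda_j^{-1}\nabla\partial_j^{-1}v-\lambda_j^{-1}\nabla_{<j}\partial_j^{-1}v.
\end{equation}
If $V_j\perp m_j$, then with $Z=-m_j\times\partial_j^{-1}V_j$,
\begin{equation}\label{eq:curl}
 V_j=\lambda_j^{-1}\curl Z-\lambda_j^{-1}\nabla_{<j}\times Z.
\end{equation}
So in a residual, a component of $f$ parallel to $m_j$, or a component of $h$ orthogonal to $m_j$, may be replaced by the last term of \eqref{eq:grad} or \eqref{eq:curl}. This gains a factor $\lambda_{j-1}/\lambda_j$, costs one plain derivative, and preserves support in $\cO_j$.

\subsection{Proof of Proposition \ref{prop:stage}}
Assume that the earlier stages have been constructed, and write $\Lambda=\Lambda_n$. Wave $n$ is given by Lemma \ref{lem:first}, or by Proposition \ref{prop:amp} together with \eqref{eq:P2}.

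\step{Bounds from the Earlier Stages}
For $1\leq j<n$, property (2), (G2) and \eqref{eq:P1} give
\begin{equation}\label{eq:Fj}
 F^j=F^{j-1}+\cos\varphi_j\;\bb_j\otimes m_j+O(\lambda_j^{-1/3})
\end{equation}
in $|\cdot|_{\varrho_j/2}$. Each profile undergoes at most three eliminations. By (G3) and the last inequality of \eqref{eq:P1}, formula \eqref{eq:Fj} thus holds at stage $n$ in $|\cdot|_{1/\Lambda}$, and for $j<n$
\begin{equation}\label{eq:old}
 |F^j|_0\leq K_{j+1},\qquad|F^j|_{1/\Lambda},\,|\bb_j|_{1/\Lambda}\leq\Lambda,\qquad\norm{(f^{n-1},h^{n-1})}_{1/\Lambda,1}\leq\Lambda e^{-K_n^2}.
\end{equation}
Also $|\det F^j-1|\leq\frac12$ everywhere, by (3). The exponent $C_1$ does not appear in these bounds, so constants will not accumulate from stage to stage. The residual of $X^0$ is zero.

\step{The Set $\cO_n$ and the Weight}
Let $\cO_n$ be the closed ball of radius $\Lambda^{-C_2}$ about the center. For $n=1$, take instead the solid torus obtained by rotating this ball about the vertical axis. If the absolute constant $C_2$ is large, then \eqref{eq:old} and Lemma \ref{lem:ode}(2) give the growth bound in (1); for $n=1$ we also use the symmetry of $X^0$. After elimination, $\cO_{n-1}$ contains the ball of radius $c\Lambda_{n-1}^{-C_2}/\lambda_{n-3}\geq1/\Lambda$ about the center. So the sets are nested.

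Let $X^{(*)}=X^{\max(n-3,0)}$, which contains no phase, and $X^{(j)}=X^{j-1}$ for active $j$. Take $\nu_1=\gamma$. For $n\geq2$ take
\[
 \nu_n=\nu_*+\sum_{j\text{ active}}\mu_j,
\]
where $\nu_*$ is a growth rate for the mean problem of $X^{(*)}$. For $n=2$ we can take $\nu_*\lesssim1$ by Lemma \ref{lem:mean}(1), and for $n\geq3$ we can take $\nu_*=K_{n-2}^C$ by \eqref{eq:crude}. In both cases $\nu_*S_n\leq\beta_{n-1}^{-1/8}$. This inequality is the reason for keeping three phases. By \eqref{eq:P2},
\begin{equation}\label{eq:loss}
 \int_0^{S_n}(\nu_n-\mu_n)\leq3\beta_{n-1}^{-1/8},\qquad W_n(0)\geq e^{-4K_n}\qquad(n\geq2).
\end{equation}
In particular, by \eqref{eq:old},
\begin{equation}\label{eq:oldres}
 \norm{(f^{n-1},h^{n-1})}_{1/\Lambda,W_n}\leq\lambda_n^{-2}.
\end{equation}

By \emph{problem $*$} we mean the mean problem for $X^{(*)}$. By \emph{problem $j$} we mean the transverse problem for $X^{(j)}$ and $m_j$, with data supported in $\cO_j$. In both we take zero as the initial time. The choice of $\nu_n$, Lemma \ref{lem:ode}(1) and Lemma \ref{lem:gevrey} show that each of these problems satisfies
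\begin{equation}\label{eq:inv}
 \norm{\xi}_{\varrho,W_n}\leq\Lambda^C\norm{(f,h)}_{\varrho,W_n},\qquad\varrho\leq4\varrho_n,
\end{equation}
if $C_1$ is large. For $n=1$ we use Lemma \ref{lem:mean}(2) for problem $*$. This is allowed because $m_1=e_3$, so that every operation of the first stage preserves axisymmetry.

\step{The Leading Term}
Let $\tin$ be the time from Definition \ref{def:adm} for wave $n$. Let $\eta_0,\eta_1\in m_n^\perp$ be the value and derivative at $\tin$ of $(\adj F^{n-1})b_n$ at the center. For $n=1$, extend them to axisymmetric fields on $\cO_1$ with constant cylindrical components. Let $\chi$ be a rescaled Gevrey-2 cutoff supported in $\cO_n$, equal to one at the center, and axisymmetric if $n=1$.

Define $\bb_n$ by the transverse problem for $X^{n-1}$ and $m_n$, with initial time $\tin$ and data
\[
 f=0,\qquad h=-R_n\chi\,(\eta_0+(t-\tin)\eta_1).
\]
Since $h\perp m_n$, the profile $\bb_n$ solves \eqref{eq:wave} at every point. It equals $R_nb_n$ at the center. Put
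\[
 \widetilde W(t)=\exp\Big(\Big|\int_{\tin}^t\mu_n\Big|-\int_{\tin}^{S_n}\mu_n\Big).
\]
By (A2) and Lemmas \ref{lem:ode} and \ref{lem:gevrey}, we have $[\bb_n]_3\leq R_nK_n^C\widetilde W$ pointwise and $\norm{\bb_n}_{4\varrho_n,\widetilde W}\leq\Lambda^C$, with $C$ independent of $C_1$. For $n=1$, $\widetilde W=W_1$. For $n\geq2$, \eqref{eq:rates} and \eqref{eq:loss} give
\[
 \widetilde W\leq1,\qquad\widetilde W\leq\exp(5\beta_{n-1}^{-1/8})\,W_n\leq\lambda_n^{1/10}W_n.
\]
We now fix $C_1$ so large that \eqref{eq:inv} and the bounds for $\bb_n$ in (2) hold.

Apply Lemma \ref{lem:res} to $X^{n-1}$ and $\xi=\lambda_n^{-1}\bb_n\sin\varphi_n$, and use \eqref{eq:adj}. Apart from terms that contain $\lambda_n^{-2}\nabla\bb_n$, the increments of $f$ and $h$ are
\[
 \lambda_n^{-1}\sin\varphi_n\,\big(\cB\bb_n+\cos\varphi_n\,(\bb_n\cdot\ddot\bb_n)m_n\big)\qquad\text{and}\qquad\lambda_n^{-1}\sin\varphi_n\;\cC\bb_n,
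\]
where $\cB,\cC$ belong to $X^{n-1}$. Both have zero average in $\varphi_n$. The first is parallel to $m_n$ and the second is orthogonal to it. By \eqref{eq:grad}, \eqref{eq:curl} and \eqref{eq:oldres}, the profile $X^{n-1}+\lambda_n^{-1}\bb_n\sin\varphi_n$ has a localized residual with
\begin{equation}\label{eq:start}
 \norm{(f,h)}_{2\varrho_n,W_n}\leq\Lambda^C\lambda_{n-1}\lambda_n^{-2+1/10}\leq\lambda_n^{-7/4}.
\end{equation}

\step{The Corrections}
We make $N=\lceil\Lambda^2\rceil$ corrections, and lower the radius by $\varrho_n/N$ each time. A use of (G2) then costs a factor $\Lambda^C$. Suppose that, at the current radius and with weight $W_n$,
\[
 X=X^{n-1}+\lambda_n^{-1}\bb_n\sin\varphi_n+\bar\xi,\qquad\norm{\bar\xi}\leq\lambda_n^{-3/2},
\]
and that $X$ is localized, with a localized residual $(f,h)$ of norm $\delta\leq\lambda_n^{-7/4}$. We claim that there is a localized $\xi$ of norm at most $\Lambda^C\delta$ such that $X+\xi$ has a localized residual of norm at most $\delta/3$ at the next radius.

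Formula \eqref{eq:Fj} also holds for $j=n$, with $\nabla X$ in place of $F^n$. We order the indices so that $*$ precedes the active ones, and let $i$ range over active indices. With $\epsilon=\Lambda^{-Q/4}$, the operators of $X$ then satisfy, for every $j$ including $*$,
\begin{equation}\label{eq:struct}
 \cB=\cB^{(j)}+\sum_{i\geq j}\cos\varphi_i\,\cB_i+O(\epsilon),\qquad\cC=\cC^{(j)}+\sum_{i\geq j}\cos\varphi_i\,\cC_i+O(\epsilon).
\end{equation}
Here $\cB^{(j)},\cC^{(j)}$ belong to $X^{(j)}$, the errors have localized coefficients measured in $|\cdot|_\varrho$, and
\[
 \cB_i\xi=(\bb_i\cdot\ddot\xi-\ddot\bb_i\cdot\xi)\,m_i,\qquad\cC_i=\adj(F^{i-1}+\bb_i\otimes m_i)-\adj F^{i-1}.
\]
These two operators involve only phases before $\varphi_i$. The range of $\cB_i$ is parallel to $m_i$, and by \eqref{eq:adj} the range of $\cC_i$ is orthogonal to $m_i$.

We construct the components of $\xi$ in decreasing order, from $j=n$ down to $j=*$. Let $\xi_j$ solve problem $j$ with data
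\begin{equation}\label{eq:tri}
 f_j+\sum_{i>j}(\cos\varphi_i\,\cB_i\xi_i)_j,\qquad h_j+\sum_{i>j}(\cos\varphi_i\,\cC_i\xi_i)_j.
\end{equation}
For active $j$ these data are supported in $\cO_j$, since the sets are nested. The solution has zero average in $\varphi_j$, since $X^{(j)}$ does not depend on $\varphi_j$. So $\xi=\sum_j\xi_j$ is localized, and $\norm{\xi}\leq\Lambda^C\delta$ by \eqref{eq:inv}.

By \eqref{eq:struct}, $f+\cB\xi$ differs by $O(\epsilon\Lambda^C\delta)$ from
\[
 V:=f+\sum_j\cB^{(j)}\xi_j+\sum_i\cos\varphi_i\,\cB_i\xi_i+\sum_j\sum_{i>j}\cos\varphi_i\,\cB_i\xi_j.
\]
A term of the double sum has only an $i$-th component, and is parallel to $m_i$. The $i$-th component of $\cos\varphi_i\,\cB_i\xi_i$ is also parallel to $m_i$, and its other components are those included in \eqref{eq:tri}. The term $\cB^{(j)}\xi_j$ has only a $j$-th component. By the choice of the $\xi_j$, therefore, $V_*$ is curl-free and each $V_j$ is parallel to $m_j$. In the same way, $h+\cC\xi$ differs by $O(\epsilon\Lambda^C\delta)$ from a profile $V'$ with $V'_*$ divergence-free and $V'_j\perp m_j$.

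We discard $V_*$ and $V'_*$, and reduce $V_j$ and $V'_j$ by \eqref{eq:grad} and \eqref{eq:curl}, where $\lambda_{j-1}/\lambda_j\leq\epsilon$. The nonlinear terms in Lemma \ref{lem:res} are at most $\Lambda^C\lambda_n\delta^2$, by (G1), (G2) and $W_n\leq1$. The new residual is localized and has norm at most
\[
 \Lambda^C(\epsilon+\lambda_n\delta)\,\delta\leq\delta/3,
\]
because $Q$ is large. This proves the claim.

Starting from \eqref{eq:start}, the sum of the corrections stays below $\Lambda^C\lambda_n^{-7/4}\leq\lambda_n^{-3/2}$, so all $N$ steps can be made. Let $\xi^n$ be this sum. Since $3^{-N}\leq\exp(-K_{n+1}^2)$, we obtain (2) and (3).

Property (4) is preserved at each step. Indeed, $\bb_n$ and the $\xi_j$ with $j$ active vanish for $a\notin\cO_1$. The Cauchy data of $\xi_*$ vanish wherever those of the second datum in \eqref{eq:tri} do. Finally, the new $h$ consists of terms supported in the $\cO_j$ and of pointwise multiples of the $\xi_j$.

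\step{The Values at the Center}
It remains to check (5). By (3), $|\det F^n-1|\leq\frac12$. Write $F,H$ for the central values of $F^{n-1},H^{n-1}$, and omit the index of wave $n$. Formula \eqref{eq:Fj} for $j=n$ gives $F^n=F+Rb\otimes m+O(\lambda_n^{-1/3})$ in $C^3$. Since $\nabla A=\ddot F-e_3\otimes\nabla\rho_0$, it follows that
\[
 (F^n)^TH^n=F^TH-Rm\otimes\ddot b+O(\lambda_n^{-1/3})\quad\text{in }C^1.
\]
On the other hand, by \eqref{eq:wave},
\[
 (F+Rb\otimes m)^T(H+R\pi k\otimes k)=F^TH-Rm\otimes\ddot b+Rm\otimes(H^T-H)b.
\]
The matrix $H^T-H$ is controlled by $\curl f^{n-1}$, so it is $O(\lambda_n^{-1})$ in $C^1$ by \eqref{eq:oldres}. As $\Lambda^C\lambda_n^{-1/3}\leq R^{-20}$, we obtain \eqref{eq:plus}. \qed

\section{The Singular Solution}\label{sec:limit}
We now eliminate all remaining phases, so that each $X^n$ is a map on $[0,S_n]\times\R^3$. The times $t_n$ increase, the times $S_n$ decrease, and $t_n<S_n$. Let $t^*=\lim t_n\in[t_1,t_1+1]$.

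\begin{proof}[End of the Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:stage}(2) and Sobolev embedding in the phases, for every $k$
\begin{equation}\label{eq:incr}
 \sum_{i\leq3}\norm{\partial_t^i(X^n-X^{n-1})(t)}_{H^k}\leq C_k\lambda_n^{2k+4}W_n(t).
\end{equation}
By \eqref{eq:rates}, for $n\geq2$ and $t\leq t_{n-1}$,
\begin{equation}\label{eq:Wsmall}
 W_n(t)\leq\exp(-c\beta_{n-1}^{-1/2})=\exp(-c\log^2\lambda_n).
\end{equation}
Hence $X^n-X^0$ converges in $C^3([0,t'],H^k)$ for all $k$ and all $t'<t^*$. The residuals tend to zero by Proposition \ref{prop:stage}(3), so the limit $X$ solves \eqref{eq:Lag}.

Each $X(t,\cdot)$ is a local diffeomorphism at bounded distance from the identity. It is thus proper, and so a diffeomorphism of $\R^3$. Define $u,T$ by $u\circ X=\dot X$ and $(\sigma^2z+\sigma T)\circ X=\rho_0$. With $Y=X-X^0$ this reads
\begin{equation}\label{eq:euler}
 u\circ X=u_\Omega\circ X^0+\dot Y,\qquad T\circ X=T_\Omega\circ X^0-\sigma Y_3.
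\end{equation}
So $(u,T)\in C([0,t^*),H^k)$ for all $k$, and by \eqref{eq:Lag} it solves \eqref{eq:BQ}.

\step{The Initial Data}
By Proposition \ref{prop:stage}(4), $(u_0,T_0)=U_\Omega$ outside $\Psi(\cO_1)$, so the data belong to $C_c^\infty(B)$. Apply \eqref{eq:incr} with $k=s+3$ at $t=0$, where $W_1(0)\leq e^{-\gamma t_1}$. With \eqref{eq:Wsmall} and \eqref{eq:euler} this gives
\[
 \norm{(u_0,T_0)-U_\Omega}_{H^s}\lesssim\sigma\big(\lambda_1^{2s+10}\sigma^{-M-C_*s}+\lambda_2^{-1}\big).
\]
Since $\lambda_1$ is an absolute power of $\sigma$, an absolute choice of $C_*$ makes the right side $O(\sigma^{-M-1})$.

\step{Closeness to the Vortex}
Elimination of phases costs no frequency in $L^2\cap L^\infty$. Proposition \ref{prop:stage}(2) therefore gives, for all $t<t^*$,
\[
 \norm{(Y,\dot Y)(t)}_{L^2\cap L^\infty}\leq\sum_n\Lambda_n^C\lambda_n^{-1}\leq\sigma^{-3}.
\]
By \eqref{eq:euler} and $\det F=1$, we get $\norm{(u,T)(t)-U_\Omega}_{L^2\cap L^\infty}\lesssim\sigma^{-2}$.

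\step{Blow-Up}
Consider the label $a_*$ at time $t_n$. By \eqref{eq:incr} and \eqref{eq:Wsmall}, the stages after the $n$-th change $F^n$ and $\dot F^n$ there by less than $R_n^{-20}$. Let $k$ and $\eta$ belong to wave $n$. From $\nabla u\circ X=\dot FF^{-1}$ and \eqref{eq:plus} we find
\[
 \nabla u(t_n,X(t_n,a_*))=R_n\,(F^{n-1}\dot\eta)\otimes k+O(K_n^C).
\]
The vectors $F^{n-1}\dot\eta$ and $k$ are orthogonal, because $\dot\eta\perp m_n$. By (A1) and (A3) they have length at least $K_n^{-C}$. Hence
\[
 |\curl u(t_n,X(t_n,a_*))|\geq R_nK_n^{-C}-K_n^C\longrightarrow\infty.
\]
By uniqueness, $t^*$ is the maximal time of existence for the data $(u_0,T_0)$.

Returning from the mollified vortex to the original one adds $O(\sigma^{-M-3})$ to the distances above. This proves \eqref{eq:close}--\eqref{eq:blow} for large $\sigma$. The last assertion of the theorem is Lemma \ref{lem:energy}.
\end{proof}

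\begin{proof}[Proof of Corollary \ref{cor:small}]
The lower bound is Lemma \ref{lem:energy} with $\Omega=0$. For the upper bound, let $B$ be the unit ball and choose $\Omega\not\equiv0$ with $\norm{u_\Omega}_{H^s}\leq\frac12$. Apply Theorem \ref{thm:main} with $M=1$ and $\sigma=1/\varepsilon$. For small $\varepsilon$ the data have $H^s$ norm at most one. Then $\varepsilon(u,T)(\varepsilon t,x)$ solves \eqref{eq:BQ} with $\sigma=1$, has data of norm at most $\varepsilon$, and blows up at time $t^*/\varepsilon$.
\end{proof}

\end{document}
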